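\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pt}{[\mathrm{pt}]}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Int}{Int}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Relative symplectic cohomology of balls and tubes\\ in closed symplectic manifolds}
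\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute over the Novikov ring the relative symplectic cohomology of an arbitrary symplectic ball in an arbitrary closed symplectic manifold, and that of its boundary and of its complement. The answer does not depend on the embedding. For the ball it is a ring of convergent power series modulo one polynomial, obtained from the characteristic polynomial of quantum multiplication by the point class. The same method computes the invariant for tubular neighborhoods of symplectic submanifolds, including the disk bundles of all Biran decompositions and their complements. No monotonicity or symmetry is assumed. As an application, a disk bundle with fibers of area $r$ over a Donaldson divisor in a $2n$-manifold has stable displacement energy at least $nr$.
\end{abstract}

\section{Introduction}

\subsection{Background}

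Varolg\"une\c s \cite{Var} attached to every compact subset $K$ of a closed symplectic manifold $(M,\omega)$ a module $SH^*_M(K)$ over the Novikov ring. After the Novikov variable is inverted, this module detects heaviness \cite{MSV}, and it has been determined in a number of situations. Its quantitative content lies in its torsion, about which much less is known.

Dickstein and Ganor \cite{DG} recently computed the whole module for toric balls in $\CP^n$, for their boundaries and for their complements. They determine every Floer differential, using the monotonicity and the unitary symmetry of $\CP^n$. In \cite[Section 1.7]{DG} they ask about balls in other manifolds, about the product structure, and about a systematic computation for disk bundles over divisors and for their complements.

We carry out these computations for general closed manifolds. It turns out that all of the torsion is determined by the small quantum product.

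\subsection{Main results}

We first fix some notation.

\begin{itemize}
\item \textbf{Novikov modules.} Let $\Lambda$ be the Novikov field over $\Q$, with variable $T$ and valuation $\val$, and let $\Lambda_{\geq0}$ be the Novikov ring. Put $\m=\Lambda_{>0}$ and $\Lambda_{(0,a]}=\m/T^a\m$. For a module or complex $A$, we write $A\la w\ra$ and $A\la w^{\pm1}\ra$ for the $T$-adic completions of $A[w]$ and $A[w^{\pm1}]$. Gradings are modulo $2$.

\item \textbf{Quantum cohomology.} Cohomology has rational coefficients. We denote by $\star$ the quantum product on $H^*(M)\otimes\Lambda$, in which a sphere $u$ has weight $T^{\omega(u)}$. Recall that $SH^*_M(M)=H^*(M)\otimes\m$.

\item \textbf{Tubes.} Let $i\colon N\hookrightarrow M$ be a closed connected symplectic submanifold of positive codimension. Let $p\colon E\to N$ be its normal bundle, with a Hermitian metric and a unitary connection. Put $\rho(\xi)=\pi|\xi|^2$. Let $\alpha$ be the $1$-form on $E\setminus N$ that vanishes on horizontal vectors and satisfies $\rho\alpha=\frac12\sum(x_jdy_j-y_jdx_j)$ on the fibers. At $\xi\in E$ the form $\omega_E=p^*\omega|_N+d(\rho\alpha)$ is the direct sum of the standard form on the fiber and a horizontal form $\omega_\xi$ on $T_{p(\xi)}N$.

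A \textbf{tube of size $R$} around $N$ is a symplectic embedding of $U=(\{\rho<R\},\omega_E)$ into $M$ extending $i$, for which $N$ has an almost complex structure $J_N$ such that
\begin{itemize}
\item[(T1)] $\omega_\xi$ tames $J_N$ for every $\xi\in U$;
\item[(T2)] every nonconstant $J_N$-holomorphic sphere has area at least $R$.
\end{itemize}
For $0<r<R$ we put $K_r=\{\rho\leq r\}\subset M$.
\end{itemize}

Every $N$ has a tube of small size. An embedded open ball of capacity $R$ is a tube of size $R$ around its center. If $[\omega]$ is integral and $N$ is a divisor dual to $k[\omega]$, the disk bundle of a Biran decomposition \cite{Bi,Gi} is a tube of size $1/k$, because there $\omega_\xi=(1-k\rho(\xi))\,\omega|_N$.

\begin{thm}\label{thm:ball}
Let $B_r$ be a symplectically embedded closed ball of capacity $r$ in a closed connected symplectic manifold $M$. Let $v_1,v_2,\ldots\in[0,\infty]$ be the valuations of the eigenvalues of the operator $\pt\star$, listed with multiplicity. Put
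\[
P_r(w)=T^r\det\big(1-T^{-r}w\,\pt\star\big),\qquad \gamma=r-\sum_j\max(r-v_j,0).
\]
Then $P_r\in\m[w]$, $\gamma>0$, and the following hold.
\begin{enumerate}
\item There is an isomorphism of algebras
\[
SH^*_M(B_r)\cong\m\la w\ra\big/P_r\,\m\la w\ra .
\]
Restriction to a concentric ball $B_{r'}\subset B_r$ is the substitution $w\mapsto T^{r-r'}w$.
\item With $d=\#\{j\mid v_j\leq r\}$ and $d_0=\#\{j\mid v_j=r\}$, there are isomorphisms of modules
\[
SH^*_M(B_r)\cong\m^{d}\oplus\bigoplus_{j=0}^\infty\Lambda_{(0,\gamma]},\qquad
SH^*_M(\partial B_r)\cong\m^{d_0}\oplus\bigoplus_{j=0}^\infty\Lambda_{(0,\gamma]}.
\]
\end{enumerate}
\end{thm}

The complement of the ball is covered by the next theorem. Given a tube of size $R>r$, let $i_*\colon H^*(N)\to H^*(M)$ be the Gysin map and define an operator $Q$ by
\begin{equation}\label{eq:Q}
[N]\star a=i_*i^*a+T^r\,Qa .
\end{equation}
So $T^rQ$ is the quantum part of multiplication by $[N]$. We will see that $Q$ has entries in $T^{R-r}\Lambda_{\geq0}$. In particular, $1-wQ$ is invertible over $\Lambda_{\geq0}\la w\ra$. Put
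\[
\cA=T^r-w\,i^*(1-wQ)^{-1}i_* .
\]

\begin{thm}\label{thm:tube}
For every tube of size $R$ in a closed symplectic manifold $M$ and every $0<r<R$:
\begin{enumerate}
\item $SH^*_M(K_r)$ is the cokernel of $\cA$ on $H^*(N)\otimes\m\la w\ra$. Restriction from $M$ is the map $i^*(1-wQ)^{-1}$.
\item $SH^*_M(\partial K_r)$ is the cokernel of $\cA$ on $H^*(N)\otimes\m\la w^{\pm1}\ra$.
\item $SH^*_M(M\setminus\Int K_r)$ is the cokernel of
\[
\begin{pmatrix} z-Q& i_*\\ i^*&T^r\end{pmatrix}\quad\text{on}\quad\big(H^*(M)\oplus H^*(N)\big)\otimes\m\la z\ra .
\]
Restriction from $M$ is the map $a\mapsto(a,0)$.
\end{enumerate}
\end{thm}

\begin{rem}[Foundations]\label{rem:found}
If $M$ is semipositive, all the counts in this paper are the classical ones. For general $M$ we use virtual counts, as the definition of $SH_M$ already does \cite{Var,Pa}. We assume that they come with the standard operations listed in Section~\ref{ss:conv} and with the PSS map. Beyond this we use only two facts: an empty moduli space counts as zero, and a regular moduli space without bubbles is counted geometrically.
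\end{rem}

\begin{exam}
In $\CP^n$ we have $\pt=h^n$ and $h^{n+1}=T$. Hence, up to the sign of the second term,
\[
P_r=T^r-T^{n(1-r)}w^{n+1}.
\]
So $\gamma=\min(r,n(1-r))$, and $d=n+1$ or $d=0$ according to whether $r\geq\frac n{n+1}$ or not. This is \cite[Theorem 1.1]{DG}.

For the complement, $Qh^j=T^{1-r}h^{j-1}$ for $j\geq1$. Theorem~\ref{thm:tube}(iii) gives generators $x_0,\dots,x_n$ with relations $zx_j=T^{1-r}x_{j-1}$ and $x_n=T^rzx_0$. These imply $T^rz^{j+1}x_0=T^{j(1-r)}x_{n-j}$ for $1\leq j\leq n$. Up to signs, one recovers the complex of \cite[Appendix C]{DG}.
\end{exam}

\begin{exam}
If $\pt$ is nilpotent in quantum cohomology, then $P_r=T^r$. Every ball, however large or knotted, then has $SH^*_M(B_r)\cong\Lambda_{(0,r]}[w]$.
\end{exam}

\begin{exam}
Let $N\subset\CP^n$ be the quadric, $n\geq2$. For $r<\frac12$ the set $\CP^n\setminus\Int K_r$ is a disk cotangent bundle of $\R P^n$. Eliminating generators in Theorem~\ref{thm:tube}(iii) shows that its relative symplectic cohomology is
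\[
\m\la z\ra\big/\big(T^{nr}z^{n+1}-2^{n+1}T^{1-r}\big)\m\la z\ra
\]
for even $n$. For odd $n$ the vanishing class of $N$ adds a summand $\Lambda_{(0,r]}[z]$.
\end{exam}

\subsection{Stable displaceability}

The \textbf{capacity} of a compact set $K$ is $c(K)=\inf\{a>0\mid T^aSH^*_M(K)=0\}$. Dickstein and Ganor proved that $c(K)\leq e_{st}(K)$, where $e_{st}(K)$ is the displacement energy of $K\times S^1$ in $M\times T^*S^1$ \cite[Section 1.4]{DG}. Define operators on $H^*(N)\otimes\Lambda_{\geq0}$ by $S_0=1$ and $S_j=i^*([N]\star)^{j-1}i_*$ for $j\geq1$. The valuation of an operator is the smallest valuation of its entries.

\begin{thm}\label{thm:cap}
Consider a tube of size $R>r$, and put $c_j=(j+1)r-\val S_j$. If $c_j\to-\infty$, then $c(K_r)=c(\partial K_r)=\max_jc_j$. Otherwise $c(K_r)=\infty$.

In particular, if the Euler class $e$ of the normal bundle satisfies $e^m\neq0$, then
\[
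e_{st}(K_r)\geq(m+1)\,r .
\]
For the disk bundles of a Biran decomposition of a $2n$-manifold, $e_{st}(K_r)\geq nr$.
\end{thm}

For a hyperplane in $\CP^n$, the last inequality is the bound of \cite{DG} for the complement of a ball.

\begin{coroll}\label{cor:width}
The capacity of a ball $B_r$ is $r$ if all $v_j>r$, and is infinite otherwise. For every compact $K\subset M$, the capacity $c(K)$ is at least the Gromov width of $\Int K$.
\end{coroll}

Positivity of $c(K)$ for sets with interior was conjectured in \cite{VarT}. It is proved for $\CP^n$ in \cite{DG}, where an inequality for general $M$, joint with Zapolsky, is also announced.

\subsection{A brief review of the proof}

We do not compute the Floer differential of any steep Hamiltonian. Put $\Gamma=\max(r-\rho,0)$, and let $L_j$ be the Floer complex of $j\Gamma$. There are two maps $L_j\to L_{j+1}$. One is the continuation map $\iota$. The other is multiplication by a class $\theta$ of $L_1$ with $T^r\theta=[N]$. This class exists because a curve that leaves $N$ has area at least $R$.

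The function $\Gamma$ generates a circle action, but only on the tube. We show that $\theta$ nevertheless behaves like a Seidel element: it acts invertibly on every relative complex supported in the tube. This can be checked modulo an arbitrarily small power of $T$, where curves cannot leave the tube and the circle action can be gauged away. It follows that there are exact triangles
\[
L_{j-1}\longrightarrow L_j\oplus L_j\longrightarrow L_{j+1}.
\]
So all the $L_j$ are determined by the two maps $\iota,\theta\colon L_0\to L_1$, and these can be read off from \eqref{eq:Q}. The limit of the $L_j$ along $\iota$ computes the complement of $K_r$, the limit along $\theta$ computes $K_r$, and the limit along $\iota\theta$ computes $\partial K_r$.

\subsection{Discussion}

Apart from \cite{DG}, the closest work is that of Jo and Kang \cite{JK}. They treat Biran decompositions of monotone manifolds, for divisors of degree below the monotonicity constant, and express the invariant of a circle bundle through the quantum cohomology of the divisor. They work over $\Z$ and invert the Novikov variable. We work over $\Q$ and keep the torsion, so neither result contains the other. Divisors in monotone manifolds are also studied in \cite{BSV}, and applications of the torsion appear in \cite{DGZ}.

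Several of our ideas have precedents. The gauge transformation is Seidel's \cite{Se}, and McDuff and Tolman \cite{MT} showed that the leading term of a Seidel element is the class of an extremal fixed component. Ritter \cite{Ri} computed the symplectic cohomology of negative line bundles from such an element, and Venkatesh \cite{Ve} related completed versions for their disk bundles to its eigenvalues. In those works the circle action is global. Our area estimate is a form of positivity of intersections, which is also the main tool of \cite{DG}. The confinement of low energy curves goes back at least to \cite{Us}, and Lemma~\ref{lem:exc} is a radial case of the Mayer--Vietoris property \cite{Var}.

We do not treat ellipsoids or normal crossings divisors, and we do not know whether the bounds of Theorem~\ref{thm:cap} on $e_{st}$ are sharp.

\paragraph*{Organization of the paper.} Section~\ref{s:floer} sets up Floer theory for radial Hamiltonians. Section~\ref{s:obst} proves the area estimate, constructs $\theta$ and computes $L_1$. Section~\ref{s:seidel} proves the local Seidel isomorphism. Theorems~\ref{thm:ball} and~\ref{thm:tube} are proved in Section~\ref{s:comp}, and the statements on capacities in Section~\ref{s:tors}.

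\section{Floer theory of radial Hamiltonians}\label{s:floer}

\subsection{Basic definitions and conventions}\label{ss:conv}

Our sign conventions are those of \cite{Var,DG}, so $\omega(X_H,\cdot)=dH$. Almost complex structures are $\omega$-tame. A solution of $(du-X_{\mathcal K})^{0,1}=0$, where $\mathcal K$ is a Hamiltonian-valued $1$-form, is weighted by $T^{E_{top}(u)}$. The topological energy $E_{top}(u)$ is the geometric energy plus the integral of the curvature of $\mathcal K$. Floer data are \textbf{monotone} if the curvature is nonnegative.

All complexes over $\Lambda_{\geq0}$ are torsion free and complete. Tensor products and homotopy colimits are completed. An \textbf{equivalence} is a quasi-isomorphism. A square that commutes up to a given homotopy is \textbf{cartesian} if its total complex is acyclic. We often use the following consequence of completeness \cite[Section 2.3]{Var}:
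\begin{equation}\label{eq:nak}
\text{if $X/T^\varepsilon$ is acyclic for some $\varepsilon>0$, then $X$ is acyclic.}
\end{equation}

Fix a tube of size $R$ and extend $\rho$ by the constant $R$ outside $U$. A \textbf{radial function} is a function $F=f(\rho)$ with $f\colon[0,R]\to\R\cup\{+\infty\}$ lower semicontinuous. We call it \textbf{smooth} if $f$ is smooth and constant near $R$, and we call $f'(t)$ its \textbf{slope} at $t$. The flow of $\rho$ on $U$ is $\xi\mapsto e^{-2\pi i\tau}\xi$. So a smooth radial function has a $1$-periodic orbit on the level $t\in(0,R)$ only if its slope at $t$ is an integer.

For radial $F$, let $SC(F)$ be the completed telescope of the Floer complexes of nondegenerate Hamiltonians $H_1<H_2<\cdots$ that converge pointwise to $F$. If $\chi_K$ equals $0$ on $K$ and $+\infty$ elsewhere, then $SC(\chi_K)$ computes $SH^*_M(K)$ by definition. The constructions of \cite{Var,TV} give the following.

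\begin{itemize}
\item[(P1)] \textbf{Continuation.} For $F\leq F'$ there is a map $SC(F)\to SC(F')$, whose cone we denote by $C(F,F')$. Cubes of functions give homotopy coherent cubes of complexes, and increasing suprema give homotopy colimits. For a constant $c\geq0$ we have $SC(F+c)=SC(F)$, and under this identification the continuation map is $T^c$. In particular, $SC(F)\otimes\m\simeq SC(F)$.

\item[(P2)] \textbf{Products.} There are products $SC(F)\otimes SC(F')\to SC(F+F')$. They are compatible with cubes of continuation maps and with adding constants, and they are associative and commutative up to homotopy. The complex $SC(0)\simeq H^*(M)\otimes\m$ acts by the quantum cap product, and $1\otimes\m$ acts by the identity. For $F=F'=\chi_K$ we get the product on $SH^*_M(K)$.
\end{itemize}

For smooth $F,F'$, the product counts pairs of pants for a small perturbation of $\mathcal K=F\beta_1+F'\beta_2$. Here $\beta_1,\beta_2$ are closed $1$-forms, equal to $(dt,0)$ and $(0,dt)$ on the two inputs and to $(dt,dt)$ on the output. Radial functions Poisson commute. Hence $\mathcal K$ is flat, and the monotone radial data needed for cubes form convex sets.

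We record two consequences of (P1). First, a square of continuous functions that is a uniform limit of cartesian squares is cartesian. Indeed, after subtracting small constants, a subsequence of the approximations increases. Second, for continuous $F$ the telescope is already complete up to equivalence, because the cone of the inclusion of its first term has cohomology killed by a power of $T$. So $H(SC(F))=\varinjlim H(CF(H_k))$. For the same reason, $H(SC(\cdot))$ commutes with increasing uniform limits, and $H(SC(F))\otimes\m=H(SC(F))$.

\subsection{Low energy splitting}

\begin{lemma}\label{lem:split}
Let $0<t<R$. Consider a compact family of monotone radial Floer data on planes, cylinders and pairs of pants, possibly with breaking. Assume that the Hamiltonians at all ends and breakings are smooth and have non-integer slope at $t$. Then there is $\varepsilon>0$ such that, for all monotone data that are sufficiently $C^\infty$-close to this family, no solution with $E_{top}<\varepsilon$ has a bubble or meets $\{\rho=t\}$.
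\end{lemma}

\begin{proof}
Take $\varepsilon$ below the minimal area of a holomorphic sphere. If the lemma fails, there are solutions $u_k$ with energies tending to zero, for data converging to the family, and points $\zeta_k$ with $\rho(u_k(\zeta_k))=t$. The point $\zeta_k$ lies in a connected piece of the domain of bounded size which also contains a circle from an end or a neck. Since no bubbling occurs, a subsequence converges on this piece to a map $u$ of zero geometric energy. Thus $du=X_{\mathcal K}$. Radial Hamiltonians preserve $\rho$, so $\rho\circ u\equiv t$. The circle then gives a $1$-periodic orbit on the level $t$, which is impossible.
\end{proof}

Consider a diagram of complexes $SC(F)$, continuation maps and products, in which all the functions are smooth with non-integer slope at $t$. Choose the approximating Hamiltonians $C^\infty$-close to these functions. By Lemma~\ref{lem:split}, modulo $T^\varepsilon$ the whole diagram splits:
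\[
SC(F)/T^\varepsilon=SC(F)^{\inn}\oplus SC(F)^{\out}.
\]
The \textbf{inner part} counts curves in $\{\rho<t\}$ and the \textbf{outer part} counts curves in $\{\rho>t\}$. Each part is defined by geometric counts that involve only the Floer data over its own region. Up to equivalence it does not depend on the small perturbations over that region, since Lemma~\ref{lem:split} also applies to the cubes that compare two choices. In particular, if $F\leq F'$ agree near $\{\rho\geq t\}$, then $C(F,F')^{\out}$ is acyclic. The same holds for the inner part if they agree near $\{\rho\leq t\}$.

\begin{lemma}[Excision]\label{lem:exc}
Let $F,a,b$ be continuous radial functions with $a,b\geq0$. Assume that $a=0$ on $\{\rho\geq t\}$ and $b=0$ on $\{\rho\leq t\}$. Then $C(F,F+a)\to C(F+b,F+a+b)$ is an equivalence, and so is the map with $a$ and $b$ interchanged.
\end{lemma}

\begin{proof}
Both claims say that one square is cartesian. By uniform approximation we may assume that $F,a,b$ are smooth, that $a$ and $b$ vanish near the level $t$, and that $F$ has non-integer slope there. In the inner part of the square, the two maps that add $b$ are equivalences. In the outer part, the two maps that add $a$ are equivalences. Now apply \eqref{eq:nak}.
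\end{proof}

\section{Obstructions and Thom classes}\label{s:obst}

Fix $r<R_1<R_2<R$. Let $J$ be a tame almost complex structure on $M$ that is \textbf{standard} on $\{\rho\leq R_2\}$: it is the complex structure of $E$ on vertical vectors and the lift of $J_N$ on horizontal vectors. By (T1), the forms
\[
\omega_\tau=p^*\omega|_N+\tau\,d\alpha\quad(0\leq\tau<R)\qquad\text{and}\qquad d\rho\wedge\alpha
\]
are nonnegative on pairs $(v,Jv)$ tangent to $\{0<\rho\leq R_2\}$.

Let $\cS$ be the set of nonincreasing $1$-Lipschitz functions $h(\rho)$ that are constant outside a compact subset of $\{\rho<R_1\}$. Note that
\begin{equation}\label{eq:osc}
h(0)<R_1+\min h\qquad\text{for }h\in\cS.
\end{equation}
Call $h\in\cS$ \textbf{strict} if it is smooth, has all slopes in $(-1,0]$, and is affine with negative slope near $N$. All $1$-periodic orbits of a strict function are constant, and $N$ is an isolated Morse--Bott family of them. Every $h\in\cS$ is an increasing uniform limit of strict functions.

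\subsection{The area estimate}

Consider homotopies $h_s$ of smooth radial functions that are constant on $\{\rho\geq R_1\}$. We require that $h_s$ is a fixed strict function for $s\gg0$, and is a fixed strict function or zero for $s\ll0$. In the latter case a finite energy solution extends over $s=-\infty$, and we call it a \textbf{plane}.

\begin{lemma}\label{lem:area}
Let $u$ be a $J$-holomorphic sphere or a finite energy solution for such a homotopy. Then $\omega(u)\geq0$. If $u$ meets $N$, or converges to $N$ as $s\to-\infty$, then either $u$ is constant or $\omega(u)\geq R_1$.
\end{lemma}

\begin{proof}
If $u$ lies in $N$, it extends to a $J_N$-holomorphic sphere and (T2) applies. Assume that it does not. Choose $g(\rho)$ supported in $\{\rho\leq R_2\}$, with slopes in $[-1,0]$ and slope $-1$ on $[0,R_1]$. Then $g(0)\geq R_1$. On $M\setminus N$ put $\omega'=\omega+d(g\alpha)$. On the support of $g$,
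\[
\omega'=\omega_{\rho+g}+(1+g')\,d\rho\wedge\alpha ,
\]
so $\omega'(v,Jv)\geq0$ everywhere. The field $X=X_{h_s}$ is tangent to the circle action, and $1+g'=0$ wherever $X\neq0$. Hence $\omega'(X,\cdot)=0$, and
\[
\omega'(\partial_su,\partial_tu)=\omega'(\partial_su,\partial_tu-X)=\omega'(\partial_su,J\partial_su)\geq0 .
\]
Therefore $\omega(u)\geq-\int u^*d(g\alpha)$. We evaluate this integral by Stokes' theorem.

Near $N$, the map $p\circ u$ is $J_N$-holomorphic, and $u$ is a section $\xi$ of $(p\circ u)^*E$ satisfying
\[
\nabla_s\xi+i\nabla_t\xi=2\pi h_s'\,\xi .
\]
So the zeros of $\xi$ are isolated. The integral of $\alpha$ over a small circle around a zero tends to the order of that zero, which is positive.

At an end that converges to $N$ we have $h_s'=-\lambda$ with $0<\lambda<1$. There $p\circ u$ extends over the puncture, and $e^{2\pi\lambda s}\xi$ is a holomorphic section of polynomial growth in $\zeta=e^{2\pi(s+it)}$. It is therefore asymptotic to a nonzero multiple of $\zeta^{k_\pm}$, and $\int_{\{s\}\times S^1}u^*\alpha\to k_\pm$. Since $\xi\to0$, we have $k_-\geq1$ at a negative end and $k_+\leq0$ at a positive end.

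At any other end, a sequence of the loops $u(s,\cdot)$ converges in $C^1$ to a point outside $N$. There is no boundary term, and we put $k_\pm=0$. Altogether,
\[
\omega(u)\geq g(0)\Big(\sum_{\text{zeros}}\operatorname{ord}\xi+k_--k_+\Big),
\]
which proves both claims.
\end{proof}

The orbits of a small perturbation of a strict function are small loops. We cap them by small disks when we speak of the area of a solution.

\begin{coroll}\label{cor:dich}
Fix a compact family of homotopies as above and a neighborhood $O$ of $N$. For all sufficiently small perturbations of the data, the following holds. Let $u$ be a sphere with a marked point on $N$, a plane with $u(-\infty)\in N$, or a cylinder whose negative end is near $N$, possibly broken and with bubbles. Then either $\omega(u)\geq R_1$, or $u$ lies in $O$ and $\omega(u)=0$.
\end{coroll}

\begin{proof}
Take a sequence of such curves of area less than $R_1$, with perturbations tending to zero, and pass to a Gromov--Floer limit. The components of the limit have nonnegative areas with sum less than $R_1$. By Lemma~\ref{lem:area}, the component that carries the marked point or the negative end is a constant in $N$. Each adjacent component meets $N$ or has its negative end on $N$, so it is constant as well, and so on. The necks stay near $N$ because $N$ is an isolated set of orbits. So the curves eventually lie in $O$ and have area zero.
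\end{proof}

Applied to spheres, with $R_1$ close to $R$, this shows that $Q$ has entries in $T^{R-r}\Lambda_{\geq0}$.

\subsection{Thom classes}

We write $\iota$ for continuation maps out of $SC(0)$.

\begin{prop}\label{prop:thom}
For $h\in\cS$ there are morphisms $\theta^h\colon H^*(N)\otimes\m\to SC(h)$, written $b\mapsto\theta^h_b$, with the following properties.
\begin{enumerate}
\item We have $\theta^0=i_*$, and $\theta^{h+c}=\theta^h$ for constant $c$. For $h_1\leq h_2$, the continuation of $\theta^{h_1}$ is homotopic to $T^{h_2(0)-h_1(0)}\theta^{h_2}$.
\item Let $h$ be smooth and affine near $N$, with negative slope on $[0,t]$ and slope greater than $-1$ at $t$. For small $\varepsilon$, the map $\theta^h$ induces an equivalence $H^*(N)\otimes\Lambda_{(0,\varepsilon]}\to SC(h)^{\inn}$.
\item If $h\geq0$ and $h(0)=r$, then in cohomology
\[
\theta^h_1\cdot a=\theta^h_{i^*a}+\iota(Qa)\qquad\text{for }a\in H^*(M)\otimes\m .
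\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose strict functions increasing to $h$, and let $H_k$ be nondegenerate perturbations of them that are small enough for Corollary~\ref{cor:dich}. Choose $\delta_k\searrow0$ with $\|H_k-h\|<\delta_k$. Represent a basis of $H^*(N)$ by Poincar\'e dual cycles $Z_b$ in $N$.

Let $c_k(b)\in CF(H_k)\otimes\Lambda$ be the PSS cocycle \cite{PSS}. It counts planes $u$ with $u(-\infty)\in Z_b$, and a plane asymptotic to $y$ contributes $T^{\omega(u)+\int H_k(y)}y$. By Corollary~\ref{cor:dich} there are two kinds of planes. Those near $N$ have exponent $h(0)$, up to an error less than $\delta_k$. All others have exponent at least $R_1+\min h-\delta_k$. By \eqref{eq:osc}, the cocycle $T^{\delta_k-h(0)}c_k(b)$ has coefficients in $\Lambda_{\geq0}$.

The same estimate holds for the planes in the homotopy between $c_{k+1}(b)$ and the continuation of $c_k(b)$. So these cocycles and homotopies define a map to $SC(h)$ from the telescope of the modules $H^*(N)\otimes T^{\delta_k}\Lambda_{\geq0}$. That telescope is equivalent to $H^*(N)\otimes\m$. This defines $\theta^h$.

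(i) The first two statements hold by construction. The usual homotopies that compare the PSS cocycles of $h_1$ and $h_2$ count families of planes with $u(-\infty)\in N$. They obey the estimate above with $h=h_2$, which gives the third statement.

(ii) Take the strict approximations to be $\lambda_kh$ minus small constants, with $\lambda_k\nearrow1$. All orbits of $H_k$ in $\{\rho<t\}$ are near $N$. Take $\varepsilon<R_1+\min h-h(0)$. By Corollary~\ref{cor:dich}, the inner differentials, continuation maps and PSS cocycles count only curves near $N$ of area zero. Up to weights that tend to $1$, the inner complex is thus the local Floer complex of the Morse--Bott family $N$. Its cohomology is $H^*(N)$ \cite{Po}.

For the unperturbed data, the planes in question are the constant maps to $Z_b$. They are cut out transversally. Indeed, the normal linearized operator is conjugate to $\bar\partial$ on sections of a trivial bundle over $\mathbb C$ that grow more slowly than $|\zeta|^\lambda$, for some $0<\lambda<1$. This operator is onto, and evaluation at the origin identifies its kernel with the fiber of $E$. Hence $c_k(b)$ represents $b$ in local Floer cohomology. Passing to the limit in $k$ proves (ii).

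(iii) Represent $a$ by a cycle $Z$ in $M$ transverse to $N$. Glue the cap product cylinder to the plane. Then $\theta^h_1\cdot a$ is $T^{-r}$ times the count of planes with $u(-\infty)\in N$ and $u(s_0,0)\in Z$. Let $s_0\to-\infty$, as in the proof that the PSS map respects products. In the limit, both marked points lie on a sphere attached to the plane.

Every curve in this family has a marked point on $N$, so the resulting homotopy obeys the same estimate and survives division by $T^r$. Constant spheres contribute $\theta^h_{i^*a}$. The other spheres have area at least $R_1>r$, and by \eqref{eq:Q} they contribute $\iota(Qa)$.
\end{proof}

\subsection{The first complex}

Recall that $\Gamma=\max(r-\rho,0)$. It belongs to $\cS$.

\begin{prop}\label{prop:L1}
The map $(a,b)\mapsto\iota(a)+\theta^\Gamma_b$ identifies $H(SC(\Gamma))$ with the cokernel of
\[
(i_*,-T^r)\colon H^*(N)\otimes\m\longrightarrow\big(H^*(M)\oplus H^*(N)\big)\otimes\m .
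\]
\end{prop}

\begin{proof}
The function $\Gamma$ is an increasing uniform limit of strict functions $h\geq0$ that vanish on $\{\rho\geq r\}$ and have negative slope wherever they are positive. By Proposition~\ref{prop:thom}(i), it suffices to prove the statement for such an $h$, with $h(0)$ in place of $r$. Let $A$ be the cokernel, and let $\Phi\colon A\to H(SC(h))$ be the map. It is well defined by Proposition~\ref{prop:thom}(i).

Let $\delta>0$. Choose $t$ with $0<h(t)<\delta$. Choose a strict function $h_0$ with $0\leq h_0\leq\min(h,\delta)$ that agrees with $h$ near $\{\rho\geq t\}$ and has negative slope on $[0,t]$. Consider the square
\[
\begin{CD}
H^*(N)\otimes\m@>{T^{h(0)-h_0(0)}}>>H^*(N)\otimes\m\\
@V{\theta^{h_0}}VV@VV{\theta^h}V\\
SC(h_0)@>>>SC(h).
\end{CD}
\]
Split the bottom row at the level $t$. Its outer part is an equivalence, and the vertical maps are equivalences onto the inner parts. So the square is cartesian by \eqref{eq:nak}. Since its top map is injective, we get a short exact sequence
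\[
0\to H^*(N)\otimes\m\to H(SC(h_0))\oplus\big(H^*(N)\otimes\m\big)\to H(SC(h))\to0 .
\]
The sequence defining $A$ maps to this one by $T^{h_0(0)}$, $\iota\oplus1$ and $\Phi$. The first two maps have kernel and cokernel killed by $T^\delta$, because $0\leq h_0\leq\delta$. So the kernel and cokernel of $\Phi$ are killed by $T^{2\delta}$.

As $\delta$ is arbitrary, they are killed by $\m$. Since $\m$ is flat and $\m^2=\m$, the map $\Phi\otimes\m$ is an isomorphism. Finally, the source and target of $\Phi$ are unchanged by tensoring with $\m$.
\end{proof}

\section{The local Seidel isomorphism}\label{s:seidel}

Fix $R'$ with $r<R'<R_1$. Choose a smooth convex $G\in\cS$ that equals $r-\rho$ on $\{\rho\leq R'\}$ and has slope greater than $-1$ beyond $R'$. Then $G\leq\Gamma$, with equality on $K_r$. By (P2), multiplication by $\theta^G_1\colon\m\to SC(G)$ gives maps
\[
\Theta\colon SC(F)\simeq SC(F)\otimes\m\longrightarrow SC(F+G)
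\]
that are natural in $F$.

\begin{thm}\label{thm:seidel}
Let $F\leq F'$ be continuous radial functions that agree outside a compact subset of $\{\rho<R'\}$. Then
\[
\Theta\colon C(F,F')\longrightarrow C(F+G,F'+G)
\]
is an equivalence.
\end{thm}

\begin{proof}
Choose $t>R'$ so close to $R'$ that $G-(r-\rho)$ is $C^2$-small on $\{\rho\leq t\}$ and has slope $\sigma\in(0,\frac12)$ at $t$. Let $\widetilde G\geq0$ be a smooth radial function that equals $G-(r-\rho)$ near $\{\rho\leq t\}$. It vanishes on $\{\rho\leq R'\}$.

By uniform approximation we may assume that $F$ and $F'$ are smooth, with slope $\frac12$ at $t$. The slopes at $t$ of $G$, $F+G$, $\widetilde G$ and $F+\widetilde G$ are $\sigma-1$, $\sigma-\frac12$, $\sigma$ and $\sigma+\frac12$. None of them is an integer. So the products with $SC(G)$ and with $SC(\widetilde G)$ split modulo some $T^\varepsilon$. The outer parts of the cones are acyclic, because $F=F'$ there. By \eqref{eq:nak}, it remains to show that
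\[
\Theta^{\inn}\colon C(F,F')^{\inn}\longrightarrow C(F+G,F'+G)^{\inn}
\]
is an equivalence.

\emph{Step 1: removing the twist.} Let $\psi_\tau$, $\tau\in\R/\Z$, be the flow of $r-\rho$ on $U$. The form $\beta_2$ on the pair of pants is closed and has integer periods. So $\beta_2=d\varphi$ for a map $\varphi$ to $\R/\Z$. For curves in $\{\rho<t\}$, the substitution
\[
u(\zeta)\longmapsto\psi_{-\varphi(\zeta)}\big(u(\zeta)\big)
\]
turns solutions for $F\beta_1+G\beta_2$ into solutions for $F\beta_1+\widetilde G\beta_2$. It does the same for small perturbations of these data, and for the families that interpolate between $F$ and $F'$. On the second input and on the output it restricts to the loop $\psi_{-t}$, which identifies the Floer cylinders in the same way.

This substitution preserves geometric energy and curvature, and hence $E_{top}$. It preserves contractibility of orbits, since the orbits of $\psi$ bound disks in the fibers. It also identifies the linearized operators, and hence the orientations, as in \cite{Se}. So it identifies the inner pairing
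\[
H\big(C(F,F')^{\inn}\big)\otimes H\big(SC(G)^{\inn}\big)\longrightarrow H\big(C(F+G,F'+G)^{\inn}\big)
\]
with the corresponding pairing for $\widetilde G$.

\emph{Step 2: the image of the Thom class.} By the proof of Proposition~\ref{prop:thom}(ii), the inner part of $\theta^G_1$ is the generator in the lowest degree of the local Floer cohomology of $N$. This degree is one-dimensional, as $N$ is connected.

The substitution turns $\lambda_kG$ into $\lambda_k\widetilde G+(1-\lambda_k)(\rho-r)$. On $\{\rho\leq t\}$ this is a $C^2$-small function whose only critical set is its minimum $N$. Its low energy Floer theory is therefore Morse theory, and the unit is represented by the generator of $H^0(N)$. Consequently, for every $\delta>0$ the inner part of $T^\delta\theta^G_1$ corresponds to the inner part of $\iota(T^\delta\cdot1)\in H(SC(\widetilde G))$, up to a nonzero rational factor.

\emph{Step 3: conclusion.} By (P1), every class in $H(C(F,F')^{\inn})$ has the form $T^\delta x$ for some $\delta>0$. The map $\Theta^{\inn}$ sends it to $x\cdot T^\delta\theta^G_1$. By Steps 1 and 2 and by (P2), the map induced by $\Theta^{\inn}$ on cohomology is thus identified, up to a nonzero factor, with the inner part of the continuation map
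\[
C(F,F')\longrightarrow C(F+\widetilde G,F'+\widetilde G).
\]
The function $F'-F$ vanishes on $\{\rho\geq R'\}$, and $\widetilde G$ vanishes on $\{\rho\leq R'\}$. So this continuation map is an equivalence by Lemma~\ref{lem:exc}, and hence so is its inner part.
\end{proof}

Write $\chi=\chi_{K_r}$, and put
\[
L_j=SC(j\Gamma),\qquad L_j^K=SC(j\Gamma+\chi),\qquad Y_j=\cone(L_j\to L^K_j).
\]
Each of these sequences carries two maps that raise $j$ by one and commute up to homotopy. One is the continuation map $\iota$. The other, denoted $\theta$, is $\Theta$ followed by the continuation map that replaces $G$ by $\Gamma$.

\begin{prop}\label{prop:three}\leavevmode
\begin{enumerate}
\item For every $j\geq1$ there is an exact triangle
\[
L_{j-1}\xrightarrow{(\iota,\theta)}L_j\oplus L_j\xrightarrow{(\theta,-\iota)}L_{j+1}\longrightarrow L_{j-1}[1].
\]
\item The map $\theta\colon L^K_j\to L^K_{j+1}$ is an equivalence.
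\item Every class in $H(Y_j/T)$ is killed by a power of $\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $F=(j-1)\Gamma$ and $F'=j\Gamma$. In
\[
C(F,F')\xrightarrow{\ \Theta\ }C(F+G,F'+G)\longrightarrow C(F+\Gamma,F'+\Gamma),
\]
the first map is an equivalence by Theorem~\ref{thm:seidel}. The second is an equivalence by Lemma~\ref{lem:exc}, because $F'-F$ vanishes on $\{\rho\geq r\}$ and $\Gamma-G$ vanishes on $\{\rho\leq r\}$. So the square formed by $\iota$ and $\theta$ is cartesian, which is the claim.

For the other two parts, choose continuous radial functions $\chi_k\geq0$ that increase to $\chi$, with $\chi_k=0$ on $\{\rho\leq r+\eta_k\}$ for some $0<\eta_k<R'-r$.

(ii) Put $F=j\Gamma+\chi$ and $F_k=j\Gamma+\chi_k$. Let $b\geq0$ be a continuous radial function with compact support in $\{\rho<R'\}$ that equals $1$ on $K_r$. By Theorem~\ref{thm:seidel}, $\Theta$ is an equivalence on $C(F_k-b,F_k)$. Passing to the homotopy colimit, it is an equivalence on $C(F-b,F)$.

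Since $F=+\infty$ outside $K_r$, we have $F-b=F-1$, and therefore $C(F-b,F)\simeq SC(F)/T$. By \eqref{eq:nak}, $\Theta\colon SC(F)\to SC(F+G)$ is an equivalence. Finally, $F+G=F+\Gamma$.

(iii) Write $D(F)=C(F,F+\chi_k)/T$. Every class in $H(Y_j/T)$ comes from $H(D(j\Gamma))$ for some $k$. Put $\eta=\eta_k$ and $G_\eta=\max(G,-\eta)$. Both $G$ and $\Gamma-\eta$ lie below $G_\eta$, and $G_\eta\leq\Gamma$. In particular, $\theta\colon D(j\Gamma)\to D(j\Gamma+\Gamma)$ factors through the second map in
\[
D(j\Gamma+\Gamma-\eta)\longrightarrow D(j\Gamma+G_\eta)\longrightarrow D(j\Gamma+\Gamma).
\]
The composition of these two maps is $T^\eta$. The first map is an equivalence by Lemma~\ref{lem:exc}, because $G_\eta=\Gamma-\eta$ on $\{\rho\geq r+\eta\}$. So the image of $\theta$ in cohomology is divisible by $T^\eta$. This holds for every $j$, and hence $\theta^l=0$ on $H(D(j\Gamma))$ as soon as $l\eta\geq1$.
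\end{proof}

\section{Computations of relative symplectic cohomology}\label{s:comp}

\subsection{Limits of the complexes $L_j$}

\begin{prop}\label{prop:pencil}
There are equivalences
\begin{align*}
SC(\chi_{M\setminus\Int K_r})&\simeq\cone\big(z\iota-\theta\colon L_0\la z\ra\to L_1\la z\ra\big),\\
SC(\chi_{K_r})&\simeq\cone\big(\iota-w\theta\colon L_0\la w\ra\to L_1\la w\ra\big),\\
SC(\chi_{\partial K_r})&\simeq\cone\big(\iota-w\theta\colon L_0\la w^{\pm1}\ra\to L_1\la w^{\pm1}\ra\big).
\end{align*}
Restriction from $M$ is $\iota\colon L_0\to L_1$ in the first case and $\theta\colon L_0\to L_1$ in the second. In the second case, $w^k\ell$ with $\ell\in H(L_1)$ corresponds to $\theta^{-(k+1)}$ applied to the image of $\iota^k\ell$ in $H(L^K_{k+1})$.
\end{prop}

\begin{proof}
Let $V_j$ be the space of homogeneous polynomials of degree $j$ in $x,y$, with $V_{-1}=0$. For $j\geq1$ put
\[
Z_j=\cone\big(y\iota-x\theta\colon L_0\otimes V_{j-2}\to L_1\otimes V_{j-1}\big).
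\]
Then $Z_1=L_1$. Put also $Z_0=L_0$, and let $x,y\colon Z_0\to Z_1$ be $\iota,\theta$. For every $j\geq1$ there is an exact triangle
\[
Z_{j-1}\xrightarrow{(x,y)}Z_j\oplus Z_j\xrightarrow{(y,-x)}Z_{j+1}\longrightarrow Z_{j-1}[1].
\]
For $j=1$ this is the definition of $Z_2$. For $j\geq2$ it comes from the exact sequences $0\to V_{l-1}\to V_l\oplus V_l\to V_{l+1}\to0$.

We construct equivalences $\phi_j\colon Z_j\to L_j$ with $\phi_{j+1}x\simeq\iota\phi_j$ and $\phi_{j+1}y\simeq\theta\phi_j$. Let $\phi_0$ and $\phi_1$ be the identity. Given $\phi_{j-1}$ and $\phi_j$, complete the pair $(\phi_{j-1},\phi_j\oplus\phi_j)$ to a morphism from the triangle above to that of Proposition~\ref{prop:three}(i). Its third component $\phi_{j+1}$ is an equivalence with the two required properties.

It follows that the homotopy colimits of the $L_j$ along $\iota$, $\theta$ and $\iota\theta$ agree with those of the $Z_j$ along $x$, $y$ and $xy$. With $z=y/x$ and $w=x/y$, these are the three cones in the statement. It remains to identify the homotopy colimits of the $L_j$.

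Along $\iota$ we obtain $SC(\chi_{M\setminus\Int K_r})$, since $j\Gamma$ increases to this function.

Along $\theta$, the homotopy colimit of the $Y_j$ is acyclic by Proposition~\ref{prop:three}(iii) and \eqref{eq:nak}. So we may replace $L_j$ by $L_j^K$. By Proposition~\ref{prop:three}(ii), the homotopy colimit is then $L_0^K=SC(\chi_{K_r})$.

Along $\iota\theta$ we may again replace $L_j$ by $L_j^K$, since $\iota$ and $\theta$ commute on $H(Y_j/T)$. The equivalences $\theta^j\colon L^K_j\to L^K_{2j}$ identify the result with the homotopy colimit of the $L_j^K$ along $\iota$. This is $SC(\chi_{\partial K_r})$, because $j\Gamma+\chi$ increases to $\chi_{\partial K_r}$.

The remaining assertions follow from the construction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tube}}

For $a\in H^*(M)\otimes\m$ and $b\in H^*(N)\otimes\m$, write $x_a=\iota(a)$ and $y_b=\theta^\Gamma_b$. By Proposition~\ref{prop:L1}, these classes generate $H(L_1)$, subject to the relations
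\begin{equation}\label{eq:rel1}
x_{i_*b}=T^ry_b .
\end{equation}
By parts (i) and (iii) of Proposition~\ref{prop:thom},
\begin{equation}\label{eq:rel2}
\theta(a)=y_{i^*a}+x_{Qa}.
\end{equation}

The module $H(L_0)$ is torsion free, and $H(L_1)$ is a finite direct sum of copies of $\m$ and $\Lambda_{(0,r]}$. Since the torsion is bounded, the Milnor sequence for reduction modulo powers of $T$ gives $H(L_j\la z\ra)=H(L_j)\la z\ra$ for $j=0,1$. The same holds for the other two completions. These modules are $T$-adically separated, so maps between them are determined by their values on polynomials.

After inverting $T$, the map $\iota$ is an isomorphism on cohomology and $\iota^{-1}\theta=T^{-r}[N]\star$. The determinants of $z-T^{-r}[N]\star$ and $1-wT^{-r}[N]\star$ are nonzero polynomials. So the three maps in Proposition~\ref{prop:pencil} are injective on cohomology, and the cohomology of each cone is the cokernel.

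For the complement, the relations are \eqref{eq:rel1} and $x_{(z-Q)a}=y_{i^*a}$. Identifying $(a,b)$ with $x_a-y_b$ gives (iii).

For $K_r$ and $\partial K_r$, the relations are \eqref{eq:rel1} and $x_{(1-wQ)a}=w\,y_{i^*a}$. Since $1-wQ$ is invertible, the latter relation eliminates the generators $x_a$:
\[
x_a=w\,y_{i^*(1-wQ)^{-1}a}.
\]
Then \eqref{eq:rel1} becomes $y_{\cA b}=0$, and \eqref{eq:rel2} becomes $\theta(a)=y_{i^*(1-wQ)^{-1}a}$. This proves (i) and (ii). \qed

\subsection{Proof of Theorem~\ref{thm:ball}}

The embedding of $B_r$ extends to a slightly larger ball, which is a tube around the center $N$. Now $\cA$ is a scalar. It lies in $\m\la w\ra$, because $i^*i_*=0$ and $Q$ has entries in $\m$. Taking the two Schur complements of one block matrix gives
\[
\det(1-wQ)\cdot\cA=\det\begin{pmatrix}1-wQ&i_*\\ w\,i^*&T^r\end{pmatrix}
=T^r\det\big(1-wQ-T^{-r}w\,i_*i^*\big)=P_r(w).
\]
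The factor $\det(1-wQ)$ is a unit of $\Lambda_{\geq0}\la w\ra$. So $P_r\in\m[w]$, and Theorem~\ref{thm:tube} gives isomorphisms of modules
\[
SH^*_M(B_r)\cong\m\la w\ra/P_r\,\m\la w\ra,\qquad SH^*_M(\partial B_r)\cong\m\la w^{\pm1}\ra/P_r\,\m\la w^{\pm1}\ra .
\]

\emph{The module structure.} We have $P_r=T^r\prod_j(1-T^{-r}\mu_jw)$, where the $\mu_j$ are the eigenvalues of $\pt\star$. The smallest valuation of a coefficient of $P_r$ is therefore $\gamma$, and in particular $\gamma>0$. Exactly $d$ roots of $P_r$ have nonnegative valuation, and exactly $d_0$ have valuation zero.

By Weierstrass preparation \cite[Section 5.2]{BGR}, $P_r=T^\gamma P'u$, where $u$ is a unit of $\Lambda_{\geq0}\la w\ra$ and $P'\in\Lambda_{\geq0}[w]$ is monic of degree $d$. Division by $P'$ gives $\m\la w\ra=\m^d\oplus P'\m\la w\ra$. Hence
\[
SH^*_M(B_r)\cong\m^d\oplus\m\la w\ra/T^\gamma\m\la w\ra=\m^d\oplus\Lambda_{(0,\gamma]}[w].
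\]
In $\Lambda_{\geq0}\la w^{\pm1}\ra$, the factor of $P'$ whose roots have positive valuation is a unit. The other factor is monic of degree $d_0$ with invertible constant term. Division by it gives the formula for $\partial B_r$. This proves (ii).

\emph{The product.} Let $\lambda\in\m$, and let $1_k(\lambda)$ be the image of $\lambda\cdot1$ under $H(SC(0))\to H(SC(\chi+kG))$. Note that $\chi+kG=\chi+k\Gamma$. The generator $y_\lambda$ equals $\theta(\lambda\cdot1)$. So by Proposition~\ref{prop:pencil}, the element $\lambda w^k$ is the unique class in $SH^*_M(B_r)$ with
\begin{equation}\label{eq:w}
\Theta^k(\lambda w^k)=1_k(\lambda).
\end{equation}
By (P2),
\[
\Theta^{k+l}\big(\lambda w^k\cdot\lambda'w^l\big)=1_k(\lambda)\cdot1_l(\lambda')=1_{k+l}(\lambda\lambda').
\]
Thus $\lambda w^k\cdot\lambda'w^l=\lambda\lambda'w^{k+l}$. Polynomials are dense and the module is separated, so the isomorphism is multiplicative.

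\emph{Restriction maps.} For $r'<r$, use the function $G'=G-(r-r')$ in place of $G$. By Proposition~\ref{prop:thom}(i) it gives the same operator $\Theta$. Under the identification
\[
SC(\chi_{B_{r'}}+kG)=SC(\chi_{B_{r'}}+kG'),
\]
the class $1_k(\lambda)$ for $B_r$ restricts to $T^{k(r-r')}$ times the class $1_k(\lambda)$ for $B_{r'}$, by (P1). By \eqref{eq:w}, the restriction of $\lambda w^k$ is $T^{k(r-r')}\lambda w^k$. This completes the proof of (i). \qed

\section{Torsion and stable displacement energy}\label{s:tors}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
The constant term of $\cA$ is $T^r$, so $\cA$ is invertible over $\Lambda[[w]]$. By the Woodbury identity and \eqref{eq:Q},
\[
\cA^{-1}=T^{-r}+T^{-2r}w\,i^*\big(1-T^{-r}w\,[N]\star\big)^{-1}i_*=\sum_{j\geq0}T^{-(j+1)r}S_j\,w^j .
\]
The coefficient of $w^j$ has valuation $-c_j$.

By Theorem~\ref{thm:tube}(i), $T^a$ kills $SH^*_M(K_r)$ exactly when $T^a\cA^{-1}$ preserves $H^*(N)\otimes\m\la w\ra$. This happens exactly when $T^a\cA^{-1}$ has entries in $\Lambda_{\geq0}\la w\ra$, that is, when $c_j\to-\infty$ and $c_j\leq a$ for all $j$. This gives the formula for $c(K_r)$. If $c_j\to-\infty$, the same series inverts $\cA$ over $\Lambda_{\geq0}\la w^{\pm1}\ra[T^{-1}]$, and Theorem~\ref{thm:tube}(ii) gives the formula for $c(\partial K_r)$.

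Modulo $\m$, the operator $S_m$ is $(i^*i_*)^m$, which is multiplication by $e^m$. If $e^m\neq0$, then $\val S_m=0$ and $c_m=(m+1)r$. Therefore
\[
e_{st}(K_r)\geq c(K_r)\geq(m+1)r .
\]
In a Biran decomposition, $e=k[\omega|_N]$, so we may take $m=n-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
If all $v_j>r$, then $d=0$ and $\gamma=r$. Otherwise $d>0$. So the first claim follows from Theorem~\ref{thm:ball}(ii).

Now let $B_r\subset K$ and $0<a\leq r$. The class $T^a\cdot1\in SH^*_M(M)$ restricts to the constant $T^a$ in $\m\la w\ra/P_r\,\m\la w\ra$. This constant is nonzero, since an equation $T^a=P_rf$ with $f\in\m\la w\ra$ would give $T^a=T^rf(0)$ and hence $a>r$. The restriction factors through $SH^*_M(K)$, so the image of $T^a\cdot1$ in $SH^*_M(K)$ is nonzero for all $0<a\leq r$. Hence $c(K)\geq r$.
\end{proof}

\end{document}
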